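\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate,a4wide}

\newtheorem{open}{Open question}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{crllr}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfntn}[thrm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}[1]{\mathrm{SL}(2,#1)}
\newcommand{\den}{\operatorname{den}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\tr}{\mathsf{T}}
\newcommand{\twotwo}[4]{\begin{bmatrix} #1 & #2 \\ #3 & #4 \end{bmatrix}}
\newcommand{\smalltwotwo}[4]{\left[\begin{smallmatrix} #1 & #2 \\ #3 & #4 \end{smallmatrix}\right]}

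\begin{document}

\title{On the freeness of semigroups generated by\\ two unitriangular rational matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A_\lambda$ and $B_\mu$ be the upper and the lower unitriangular two-by-two matrices with off-diagonal entries $\lambda$ and $\mu$.
They generate a free semigroup whenever $\lambda\mu \ge 1$.
In 1978, Brenner and Charnow found relations for special values of $\lambda\mu$ below $1$.
Guyot later asked whether $A_\lambda$ and $B_\lambda$ generate a free semigroup for some rational $\lambda$ with $|\lambda|<1$.

We answer this question in the negative.
More generally, for all positive rational numbers $\lambda$ and $\mu$, the semigroup generated by $A_\lambda$ and $B_\mu$ is free iff $\lambda\mu\ge 1$.
The proof does not exhibit a relation.
It shows $(i)$ that the quotients $g^{-1}h$ of two products with different first factors occupy a positive proportion of the matrices near the identity with suitable denominators, and $(ii)$ that this forces two such products to be equal.
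\end{abstract}

\sloppy

\section{Introduction}

We start with some notation.
The results are stated in Section~\ref{sec:results}, and the plan of the proof is given in Section~\ref{sec:contrib}.

All matrices are two-by-two.
The group $G := \SL{\R}$ is equipped with a Haar measure and with the distance induced by the operator norm.
A vector or a matrix is \emph{positive} if all its entries are positive.
The \emph{slope} of a row or column $(x_1,x_2)$ is $x_1/x_2$.
Matrices act on the slopes of columns by linear fractional maps, written $z \mapsto g(z)$.
Logarithms are in base $2$, and $H$ denotes Shannon entropy.
Both $X \ll Y$ and $X = O(Y)$ mean that $|X|$ is at most a constant times $Y$, and $X \asymp Y$ means $X \ll Y \ll X$.

\subsection{Unitriangular codes} \label{sec:results}

A subset of a semigroup is a \emph{code} if no element of the semigroup admits two distinct factorizations over it.
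For each $\lambda\in\R$, put
$$
A_\lambda := \twotwo{1}{\lambda}{0}{1}
\qquad\text{and}\qquad
B_\lambda := \twotwo{1}{0}{\lambda}{1}\,.
$$

\begin{thrm} \label{th:main}
Let $\lambda$ and $\mu$ be positive rational numbers.
The set $\{A_\lambda,B_\mu\}$ is a code under matrix multiplication iff $\lambda\mu\ge1$.
\end{thrm}

Conjugation by a diagonal matrix turns $(A_\lambda,B_\mu)$ into $(A_1,B_t)$, where $t:=\lambda\mu$.
The ``if part'' is classical: $A_1$ and $B_t$ map $(0,\infty)$ onto $(1,\infty)$ and $(0,1/t)$, and these intervals are disjoint when $t\ge1$.
The paper is devoted to the ``only if part''.

\begin{crllr} \label{cor:guyot}
For every $\lambda\in\Q$, the set $\{A_\lambda,B_\lambda\}$ is a code iff $|\lambda|\ge1$.
\end{crllr}

\begin{proof}
The case $\lambda=0$ is trivial. Otherwise the pair is conjugate to $(A_1,B_{\lambda^2})$.
\end{proof}

\begin{crllr} \label{cor:integer}
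For all positive integers $m$, $n$, $x$, $y$, the set
$\left\{\smalltwotwo{m}{x}{0}{m},\smalltwotwo{n}{0}{y}{n}\right\}$
is a code iff $xy\ge mn$.
\end{crllr}

\begin{proof}
The matrices are $mA_{x/m}$ and $nB_{y/n}$.
A relation between them yields one between $A_{x/m}$ and $B_{y/n}$, as is seen by taking determinants.
Conversely, a relation $w=w'$ between the latter may be assumed to have different first letters.
Then $ww'=w'w$ is a non-trivial relation that is unaffected by the scalars.
\end{proof}

\subsection{Earlier work}

Brenner and Charnow \cite{BC} obtained relations for special parameters, such as $t=(mn-m-n-1)/(mn)$.
Cassaigne and Nicolas \cite{CN} came back to these matrices in their study of the freeness problem over $\N^{2\times2}$.
They proved that the rational numbers $\lambda$ for which $\{A_\lambda,B_\lambda\}$ is not a code accumulate at $1$, and they recorded Guyot's question \cite[Section~6.2.2]{CN}, which Corollary~\ref{cor:guyot} answers.
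Smilga \cite{Smilga} found further sequences of parameters, and he states the conjecture that $\{A_1,B_t\}$ is not a code for any rational $t\in(-4,1)$.
Theorem~\ref{th:main} proves that conjecture for all positive $t$.
Negative values of $t$ are not treated here.

The analogous question for groups goes back to Lyndon and Ullman \cite{LU}.
Kim and Koberda \cite{KK} settled it for small numerators, and Brody, Fisher, Mj, and van Limbeek \cite{BFML} answered it conditionally on the Greenberg--Shalom hypothesis.
A relation in the semigroup is also a relation in the group, so Theorem~\ref{th:main} shows that the group is not free for rational $t$ with $0<|t|<1$.
The converse implication is not available, because a group relation may involve inverses.

Our proof borrows several ideas.
The states introduced below play the role of the remainders in the Sardinas--Patterson algorithm, and also that of the relative configurations of two Cantor sets in the work of Moreira and Yoccoz \cite{MY}.
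The exponent $\delta>1/2$ in Lemma~\ref{lem:words} reflects Beardon's observation on groups with parabolic elements \cite{Beardon}.
Proposition~\ref{prop:transport} rests on a second moment estimate in the style of Marstrand \cite{Marstrand}.
Lemma~\ref{lem:entropy} is an entropy form of the subcritical multislicing estimate of B\'enard and He \cite{BH}.
All of this is proven below.
The only deep results used without proof are the two stated in Section~\ref{sec:tools}.

\subsection{Contribution} \label{sec:contrib}

The proof studies the set $\calr$ of all matrices $g^{-1}h$, where $g$ and $h$ are products of generators with different first factors.

\paragraph{Section~\ref{sec:words}.}
We construct many products with prescribed real shape and prescribed congruence class.

\paragraph{Section~\ref{sec:approx}.}
We show that every matrix near the identity is within $2^{-j}$ of an element of $\calr$ with denominator $2^{O(j)}$.

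\paragraph{Section~\ref{sec:transport}.}
We show that Haar measure can be transported, with an exponentially small loss, by maps $u\mapsto g^{-1}uh$ in which the congruence classes of $g$ and $h$ are prescribed.

\paragraph{Section~\ref{sec:density}.}
We iterate the transport, starting from the elements found in Section~\ref{sec:approx}.
An entropy inequality keeps them well distributed for long enough.
We deduce that $\calr$ has positive density.

\paragraph{Section~\ref{sec:final}.}
We prove that $\calr$ meets its mirror image, which yields a relation.

\subsection{Reachable states} \label{sec:states}

For the rest of the paper, fix $t=a/b$ in lowest terms with $0<a<b$.
Put $A:=A_1$ and $B:=B_t$, and let $M$ be the monoid they generate.
Note that $B^b=B_a$ is an integer matrix.

Put $\Gamma:=\SL{\Z[1/b]}$.
For $u\in\Gamma$, the \emph{denominator} $\den(u)$ is the least $D\ge1$ such that $Du$ is an integer matrix.
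The letter $D$ always denotes a positive integer whose prime factors divide $b$.
We write $u\equiv x \pmod{b^n}$ if $b^{-n}(u-x)$ is an integer matrix.
By the Smith normal form, two elements of $\Gamma$ have the same denominator iff they lie in the same double coset of $\SL{\Z}$.

\begin{dfntn}[Moves]
A \emph{move} is a pair $m=(g,h)\in M\times M$.
It acts on $G$ by $m\cdot u:=g^{-1}uh$, and we write $m^{-1}\cdot v:=gvh^{-1}$.
The set of \emph{reachable states} is
$$
\calr:=\left\{g^{-1}h : g\in AM,\ h\in BM\right\}.
$$
\end{dfntn}

Every move preserves Haar measure and maps $\calr$ into itself.
Put $S:=\diag(1,-1)$ and $\tilde g:=Sg^{-1}S$.
The map $g\mapsto\tilde g$ exchanges the diagonal entries, fixes $A$ and $B$, and reverses products.
Hence it maps $M$ onto $M$.

\begin{lmm} \label{lem:mirror}
If $\calr\cap S\calr S\neq\emptyset$ then $\{A,B\}$ is not a code.
\end{lmm}

\begin{proof}
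Suppose $g^{-1}h=Sg_1^{-1}h_1S=\tilde g_1\tilde h_1^{-1}$ with $g\in AM$, $h\in BM$, and $g_1,h_1\in M$.
Then $g\tilde g_1=h\tilde h_1$, and the two sides start with different letters.
\end{proof}

For a positive matrix $h\in G$, put $\theta(h):=h_{12}/h_{22}$ and $y(h):=h_{21}/h_{22}$.
With $d:=h_{22}$, we have
\begin{equation} \label{eq:gauss}
h=A_{\theta(h)}\diag(d^{-1},d)\,B_{y(h)}
= d\begin{bmatrix}\theta(h)\\1\end{bmatrix}\begin{bmatrix}y(h)&1\end{bmatrix}+\diag(d^{-1},0)\,.
\end{equation}
We call $(\theta(h),y(h),\log d)$ the \emph{coordinates} of $h$.
Transposition exchanges the first two of them.
In coordinates $(\theta,y,s)$, Haar measure has density proportional to $2^{2s}$.

Finally, fix a closed ball $U_0$ around the identity that is small enough for two properties to hold.
First, $u^{-1}u'\notin\SL{\Z}$ for any distinct $u,u'\in U_0$.
Second, for $u\in U_0$, multiplication by $u^{\pm1}$ sends each positive row or column with slope in $[t/2,4]$ to a positive one, and it changes the slope by at most $1/20$.
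Note that $SU_0S=U_0$.

\subsection{Two results from the literature} \label{sec:tools}

\begin{thrm}[Hecke points \cite{COU}] \label{th:hecke}
There exists $\kappa_0>0$ with the following property.
Let $\Omega\subseteq G$ be compact.
For every $D$ and every $\rho\in[D^{-\kappa_0},1]$, a ball of radius $\rho$ centered in $\Omega$ contains $O(\rho^3D^2)$ matrices $u$ such that $Du$ is an integer matrix.
\end{thrm}

This is the usual consequence of the main estimate of \cite{COU}.
The Hecke operator of index $D^2$ has $O(D^2)$ terms, since the prime factors of $D$ are fixed.
Once normalized, it has norm $O(D^{-\kappa})$ on the functions of mean zero in $L^2(\SL{\Z}\backslash G)$, for some $\kappa>0$.
Testing it on two balls of radius $O(\rho)$ bounds the count by $O(D^2(\rho^3+D^{-\kappa}))$.

\begin{thrm}[Bourgain and Varj\'u \cite{BV}] \label{th:BV}
Let $\Sigma$ be a finite symmetric subset of $\SL{\Z}$ that generates a Zariski dense subgroup.
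As $n$ runs over the positive integers, the Cayley graphs of the reductions of that subgroup modulo $n$, with respect to $\Sigma$, form a family of expanders.
\end{thrm}

\section{Products with prescribed properties} \label{sec:words}

\subsection{Slopes and congruences}

\begin{lmm} \label{lem:follow}
Let $I\subseteq(0,\infty)$ be a compact interval.
For every $\theta\in I$ and every large $X$, there is a product $h$ of $O(\log X)$ letters $A$, $B$ such that all entries of $h$ are $\asymp X$ and the slopes of both columns of $h$ are $\theta+O(X^{-2})$.
The same holds with rows in place of columns.
\end{lmm}

\begin{proof}
Since $t<1$, we may fix $\theta_*\in(1,1/t)$.
Enlarge $I$ so that it contains $\theta_*-1$ and $\theta_*/(1-t\theta_*)$.
Send $z\in I$ to $A^{-1}(z)=z-1$ if $z\ge\theta_*$, and to $B^{-1}(z)=z/(1-tz)$ otherwise.
The image stays in $I$.
The orbit of $\theta$ thus defines an infinite word over $\{A,B\}$, and each prefix $h$ satisfies $\theta\in h((0,\infty))$.

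The first map lowers $z$ by $1$ and the second lowers $1/z$ by $t$, so runs of equal letters have bounded length.
Every long prefix therefore starts and ends with a positive matrix from a finite set, which makes its four entries comparable.
Its norm grows exponentially with its length, by a bounded factor per letter.
Stop when the norm exceeds $X$.
The slopes of the columns are the endpoints of $h((0,\infty))$, an interval of length $1/(h_{21}h_{22})$.

For rows, use $h\mapsto\diag(1,t)\,h^\tr\diag(1,t)^{-1}$, which reverses products and exchanges $A$ and $B$.
\end{proof}

\begin{lmm} \label{lem:congr}
Let $n\ge1$ and let $z\in\Gamma$ be such that $\den(z)$ divides $b^n$.
There exists $f\in M$ with $f\equiv z\pmod{b^n}$ and $\|f\|\le2^{O(n)}$.
\end{lmm}

\begin{proof}
Write $\den(z)=\prod_p p^{e_p}$ and put $\omega:=\prod_{p\mid b}(AB^{b/p})^{e_p}$.
The matrix $AB^{b/p}$ has denominator $p$ and trace $2+a/p$, so its $e$th power has denominator $p^e$.
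Hence $\den(\omega)=\den(z)$, and $z=k_1\omega k_2$ for some $k_1,k_2\in\SL{\Z}$.

Every element of $\SL{\Z/b^{2n}\Z}$ is a product of a bounded number of elementary matrices.
As $a$ is prime to $b$, each of those is the reduction of $A^i$ or $B^{bi}$ with $0\le i<b^{2n}$.
Replace $k_1$ and $k_2$ with the corresponding elements of $M$.
\end{proof}

\subsection{Random products}

The next lemma is where we use the fact that the generators are unipotent.

\begin{lmm} \label{lem:words}
There exists $\delta\in(1/2,1)$ with the following property.
Let $I\subseteq(0,\infty)$ be a compact interval, let $L\ge1$, and let $\Lambda$ be a sufficiently large even integer.
Let $k$ be large and put $R:=\Lambda k$.
For every $(\theta,y,s)\in I\times I\times[-L,L]$ and every $x\in\Gamma$ with $\den(x)\mid b^k$, there is a random positive matrix $h\in M$, taking finitely many values, such that:
\begin{enumerate}[$(i)$.]
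\item $h\equiv x\pmod{b^{2k}}$;
\item the coordinates of $h$ are $(\theta,y,R/2+s)+O(2^{-k})$;
\item for every interval $J$ with $|J|\ge2^{-R}$, each of the events $\theta(h)\in J$ and $y(h)\in J$ has probability $O((2^k|J|)^\delta)$.
\end{enumerate}
The implied constants do not depend on $k$, $\theta$, $y$, $s$, or $x$.
\end{lmm}

\begin{proof}
For an integer $Y$, consider the \emph{blocks}
$$
A^iB^{bj}=\twotwo{1+aij}{i}{aj}{1},\qquad i,j\ge1,\quad Y\le ij\le2Y\,.
$$
Put $Z:=8aY$.
A product of $n$ blocks has norm between $(Z/8)^n$ and $Z^n$.
The number $P$ of blocks is at least $\sum_{i\le Y}\lfloor Y/i\rfloor$, so we can fix $Y$ such that $P\ge2^{20}Z$.
Distinct blocks map $(1,\infty)$ to disjoint subintervals of $(1,\infty)$, and the same is true of their action on the slopes of rows.
Put $\delta:=1/2+1/(4\log Z)$.

\paragraph{Construction.}
By Lemma~\ref{lem:follow}, choose products $h_1$, $h_2$ of $O(k)$ letters, with entries $\asymp2^{k/2}$, such that the columns of $h_1$ have slopes $\theta+O(2^{-k})$ and the rows of $h_2$ have slopes $y+O(2^{-k})$.
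Put $n:=\lfloor(R/2-C_1k)/(2\log Z)\rfloor$, where $C_1$ is chosen below.
Let $e$, $e'$ be independent uniformly random products of $n$ blocks.
We take
$$
h:=h_1\,e\,f\,e'\,h_2,\qquad f:=f_0A^N,
$$
where $f_0$ and $N$ depend on $e$ and $e'$.
In what follows, the constants in exponents $O(k)$ do not depend on $\Lambda$.

Since $e$ and $e'$ are integer matrices, $z:=(h_1e)^{-1}x(e'h_2)^{-1}$ has a denominator dividing $b^{O(k)}$.
Lemma~\ref{lem:congr} provides $f_0\in M$, of norm $2^{O(k)}$, that is congruent to $z$ modulo a power $b^{O(k)}$ large enough to give~$(i)$ when $N=0$.
Property~$(i)$ persists whenever $N$ is a multiple of a suitable power $b^{O(k)}$.
As $N$ runs over these multiples, $h_{22}$ runs over an increasing arithmetic progression whose first term and difference are at most $Z^{2n}2^{O(k)}$.
So, if $C_1$ is large enough, we can choose $N$ such that $\log h_{22}=R/2+s+O(2^{-k})$.
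Now~$(ii)$ holds.

The entries of $h_1e$ are comparable to each other, and so are those of $e'h_2$.
Therefore
$$
\|f\|\ll2^{R/2}(Z/8)^{-2n}\le2^{6n+O(k)}\,.
$$
There are $2^{O(k)}$ possible values of $f_0$, and $N\le\|f\|$.
Hence $f$ takes at most $2^{6n+O(k)}$ values.

\paragraph{Proof of $(iii)$.}
We treat $\theta(h)=h(0)$; the case of $y(h)$ is the same with rows in place of columns.
A positive matrix $g\in G$ maps $(1,\infty)$ onto an interval of length at least $\|g\|^{-2}/2$.
Let $|J|=2^{-k}Z^{-2i}$ with $0\le i<2n$.

First, let $i<n$.
The point $h(0)$ lies in the image of $(1,\infty)$ under $h_1$ times the first $i$ blocks of $e$.
These images are disjoint and have length $\gg|J|$.
So $O(1)$ of them meet $J$, and the probability is $O(P^{-i})$.

Second, let $i\ge n$.
By the first case, only $O(1)$ values of $e$ can lead to $h(0)\in J$.
Fix one of them, and fix a value of $f$.
The images of $(1,\infty)$ under $h_1ef$ times the first $i-n$ blocks of $e'$ are disjoint and have length $\gg|J|\,\|f\|^{-2}$.
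Summing over the values of $f$, we bound the probability by $2^{18n+O(k)}P^{-i}$.

If $\Lambda$ is large then $n/k$ is large, and in both cases the probability is $O((2Z)^{-i})$.
This is $O((2^k|J|)^\delta)$, because $Z^{2\delta}=\sqrt2\,Z$.
For the smaller intervals with $|J|\ge2^{-R}$, use $i=2n-1$ and note that
$(2Z)^{-2n}\ll(Z^{-4n}2^{-2C_1k})^\delta\ll 2^{-R\delta}$ when $n\ge2C_1k$.
\end{proof}

\section{Approximation by reachable states} \label{sec:approx}

\begin{lmm} \label{lem:triangular}
Let $X$ be large, and let $T=\smalltwotwo{\alpha_0}{\beta_0}{0}{1/\alpha_0}$ with $X^{-1}\le\alpha_0\le X$ and $|\beta_0|\le X$.
There exists $u\in\calr$ with $\|u-T\|\ll X^{-1}$ and $\den(u)\le X^{O(1)}$.
\end{lmm}

\begin{proof}
Write the current state as $\smalltwotwo{\alpha}{\beta}{\gamma}{\omega}$, and start from $A^{-1}B=\smalltwotwo{1-t}{-1}{t}{1}$.
A \emph{round} consists of four moves, with exponents in $\N$:
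\begin{enumerate}
\item multiply on the left by a power of $A^{-1}$ to bring $\alpha$ into $(0,\gamma]$;
\item multiply on the right by a power of $A$ to bring $\beta$ into $[-\alpha,0)$;
\item multiply on the right by a power of $B$ to bring $\alpha$ into $(0,t|\beta|]$;
\item multiply on the left by a power of $B^{-1}$ to bring $\gamma$ into $(0,t\alpha]$.
\end{enumerate}
Each move preserves the signs $\alpha,\gamma,\omega>0>\beta$, so all of them are possible.
A round multiplies $\gamma$ by at most $t^2$, leaves $\alpha$ below the former value of $\gamma$, and multiplies the denominator by at most $b^2$.
Perform $O(\log X)$ rounds, then multiply on the left by $B^{-2}$.
We obtain $u_1\in\calr$ with denominator $X^{O(1)}$ and with
$$
\gamma=-\sigma,\qquad 0<\sigma\le X^{-20},\qquad \alpha\asymp\sigma,\qquad \omega\ge1/\alpha\,.
$$

The state $A^{-m}u_1A^n$ has the same denominator and the same lower left entry.
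Its other entries are $\alpha'=\alpha+m\sigma$, $\omega'=\omega-n\sigma$, and $\beta'=(1-\alpha'\omega')/\sigma$.
Put
$$
F(m):=\frac1\sigma\left(\omega-\frac{1-\sigma\beta_0}{\alpha+m\sigma}\right),
\qquad\text{so that}\qquad
\beta'=\beta_0+\alpha'\,(n-F(m))\,.
$$
It suffices to find $m\in\N$ such that $|\alpha'-\alpha_0|\le X^{-3}$ and $F(m)$ is within $O(X^{-2})$ of an integer $n$.
That integer is positive because $\omega$ is large.

As $\alpha'$ runs over $[\alpha_0,\alpha_0+X^{-3}/2]$, the derivative $F'(m)=(1-\sigma\beta_0)/\alpha'^2$ runs over an interval of length $\gg X^{-6}$, and $F''(m)\ll\sigma X^3$.
Choose a prime $p\asymp X^7$ and a non-integer fraction $i/p$ in that interval.
Choose $m_0\in\N$ in the corresponding range with $F'(m_0)=i/p+O(\sigma X^3)$.
For $0\le l<p$, we have
$$
F(m_0+l)=F(m_0)+li/p+O(X^{-3})\,,
$$
and one of these values is within $O(X^{-3})$ of an integer.
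\end{proof}

\begin{prpstn} \label{prop:approx}
For every $v\in U_0$ and every $j\ge1$, there exists $u\in\calr$ with $\|u-v\|\le2^{-j}$ and $\den(u)\le2^{O(j)}$.
\end{prpstn}

\begin{proof}
We may assume that $j$ is large.
The bottom row of $Bv$ is positive, with a slope $y$ close to $t$.
By Lemma~\ref{lem:follow}, there is a product $h$ of $O(j)$ letters with entries $\asymp2^j$ and $y(h)=y+O(2^{-2j})$.
Put $v':=vB_{y(h)-y}$.
The bottom rows of $Bv'$ and $h$ are positively proportional, so $T:=Bv'h^{-1}$ is upper triangular with positive diagonal.
Its entries are $O(2^j)$.
Lemma~\ref{lem:triangular} with $X=2^{4j}$ gives $u_1\in\calr$ close to $T$.
Then $u:=B^{-1}u_1h$ is reachable and equals $v+O(2^{-2j})$.
\end{proof}

\section{Transport of Haar measure} \label{sec:transport}

\subsection{A second moment estimate}

\begin{prpstn} \label{prop:transport}
Let $U$, $V\subseteq G$ be compact sets with smooth boundaries and equal positive measures.
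Let $\theta_0,y_0>0$ be such that $u^{-1}(\theta_0,1)^\tr$ and $(y_0,1)v$ are positive for all $u\in U$ and $v\in V$.
Let $\varepsilon>0$ and let $\Lambda$ be a sufficiently large even integer.
There exist $\kappa,C>0$ such that the following holds for all large $k$, with $R:=\Lambda k$.

For all $x,x'\in\Gamma$ whose denominators divide $b^k$, there are finitely many moves $m=(g,h)$ and functions $p_m\colon G\to[0,1]$ such that:
\begin{enumerate}[$(i)$.]
\item $g\equiv x$ and $h\equiv x'\pmod{b^{2k}}$;
\item the entries of $g$ and $h$ are $\asymp2^{R/2}$, and $|\theta(g)-\theta_0|,\,|y(g)-y_0|\le\varepsilon$;
\item $p_m(u)=0$ unless $u\in U$ and $m\cdot u\in V$, and the Lipschitz constants of the $p_m$ add up to at most $2^{Ck}$;
\item $\sum_mp_m(u)\le1$ and $\sum_mp_m(m^{-1}\cdot v)\le1$ for all $u,v\in G$;
\item $\int_U\left(1-\sum_mp_m\right)\le2^{-\kappa k}$.
\end{enumerate}
\end{prpstn}

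We call such a family a \emph{transport} from $U$ to $V$ in the classes $(x,x')$.

\begin{proof}
Normalize Haar measure so that $U$ and $V$ have measure $1$.
Put $\varphi(u):=\min(1,2^{k/10}\operatorname{dist}(u,G\setminus U))$, and define $\psi$ from $V$ in the same way.
Both functions have integral $1-O(2^{-k/10})$.

Let $\calb_0$ be the box, in coordinates, of half-sides $(\varepsilon,\varepsilon,1)$ around $(\theta_0,y_0,R/2)$.
Shrink $\varepsilon$ if necessary.
By~\eqref{eq:gauss}, there are $I$ and $L$ such that $u^{-1}gv$ is positive and lies in the box
$$
\calb:=I\times I\times[R/2-L,R/2+L]
$$
for all $g\in\calb_0$ and all $u$, $v$ in fixed neighborhoods of $U$, $V$.
Let $\eta_0$ be the restriction of Haar measure to $\calb$.
Its mass is $\asymp2^R$.

Cut $\calb$ into boxes of side $\asymp2^{-k}$.
On each of them, replace $\eta_0$ with a measure of the same mass, proportional to the law given by Lemma~\ref{lem:words} for the center of the box and the class $x'$.
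Let $\eta$ be the resulting measure on $M$.
In the same way, the uniform probability on the box of half the size of $\calb_0$ and the class $x$ yield a probability measure $\nu$ on $M\cap\calb_0$.
For every interval $J$ with $|J|\ge2^{-R}$, we have
\begin{equation} \label{eq:frostman}
\nu\{\theta\in J\}\ll|J|^\delta,\qquad(\eta+\eta_0)\{\theta\in J\}\ll2^R|J|^\delta,
\end{equation}
and likewise for $y$.
Indeed, if $|J|\le2^{-k}$ then only a fraction $O(2^{-k})$ of the small boxes contribute, and $2^{-k}(2^k|J|)^\delta\le|J|^\delta$.
For longer intervals, the fraction that contributes is $O(|J|)$.

Put
$$
\Phi(u):=\iint\psi(g^{-1}uh)\,d\nu(g)\,d\eta(h),\qquad
\Psi(v):=\iint\varphi(gvh^{-1})\,d\nu(g)\,d\eta(h)\,.
$$
If $\eta$ were replaced with $\eta_0$, we would get the constant $\int\psi$ on $U$ and the constant $\int\varphi$ on $V$.
We claim that, for some $\kappa'>0$,
\begin{equation} \label{eq:variance}
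\int\varphi\cdot\Big(\Phi-\textstyle\int\psi\Big)^2\ll2^{-\kappa'k}
\qquad\text{and}\qquad
\displaystyle\int\psi\cdot\Big(\Psi-\textstyle\int\varphi\Big)^2\ll2^{-\kappa'k}\,.
\end{equation}
The second estimate is the first one applied to the transposes of $g$ and $h$, because the inverse transpose of $gvh^{-1}$ is $(g^\tr)^{-1}(v^\tr)^{-1}h^\tr$.

The first integral in~\eqref{eq:variance} equals $\iint K(h,h')\,d(\eta-\eta_0)(h)\,d(\eta-\eta_0)(h')$, where
$$
K(h,h'):=\iiint\varphi(u)\,\psi(g^{-1}uh)\,\psi(g'^{-1}uh')\,du\,d\nu(g)\,d\nu(g')\,.
$$
Write $\theta:=\theta(h)$, $\theta':=\theta(h')$, and $\rho:=2^{-R}+|\theta-\theta'|$.

\paragraph{Size of $K$.}
Suppose that $u$ is near $U$ and that $v:=g^{-1}uh$ is near $V$.
Since $(y(g),1)v$ is positive and bounded away from zero, we have
$$
u(\theta)=g(v(0))=\theta(g)+O(2^{-R})\,.
$$
Likewise, $u(\theta')=\theta(g')+O(2^{-R})$.
These two conditions force $|\theta(g)-\theta(g')|\ll\rho$, which has $\nu\otimes\nu$-probability $O(\rho^\delta)$.
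They also confine $u(\theta)$ to an interval of length $O(2^{-R})$, and the difference quotient $(u(\theta')-u(\theta))/(\theta'-\theta)$ to an interval of length $O(2^{-R}/\rho)$.
Together with $u_{21}$, these two quantities are local coordinates for $u$, uniformly in $\theta$ and $\theta'$.
Hence the triples $(u,g,g')$ for which $u$ is near $U$ and both $g^{-1}uh$ and $g'^{-1}uh'$ are near $V$ form a set of measure
\begin{equation} \label{eq:support}
O(2^{-2R}\rho^{\delta-1})\,.
\end{equation}
In particular, \eqref{eq:support} bounds $K(h,h')$.
Put $\sigma:=2^{-k/5}$.
By~\eqref{eq:frostman} and a dyadic decomposition, the integral of $K$ against $(\eta+\eta_0)^{\otimes2}$ over the pairs with $\rho\le4\sigma$ is $O(\sigma^{2\delta-1})$.
This is where $\delta>1/2$ is needed.

\paragraph{Regularity of $K$.}
Let $|\theta-\theta'|\ge\sigma$, and let $\hat h$ have coordinates within $O(2^{-k})$ of those of $h$.
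Let $n$ be the unipotent matrix that fixes $\theta'$ and maps $\theta$ to $\theta(\hat h)$.
Its distance to the identity is $O(2^{-k}\sigma^{-2})$.
By~\eqref{eq:gauss}, we can write
$$
\hat h=nh\,e\qquad\text{and}\qquad n^{-1}h'=h'e',
$$
where $e$ and $e'$ are lower triangular and within $O(2^{-k}\sigma^{-2})$ of the identity.
Substituting $un^{-1}$ for $u$ gives
$$
K(\hat h,h')=\iiint\varphi(un^{-1})\,\psi(g^{-1}uh\,e)\,\psi(g'^{-1}uh'e')\,du\,d\nu(g)\,d\nu(g')\,.
$$
From~\eqref{eq:support} and the Lipschitz bounds on $\varphi$ and $\psi$, we deduce
$$
|K(\hat h,h')-K(h,h')|\ll2^{k/10}\,2^{-k}\sigma^{-2}\,2^{-2R}\sigma^{-1}=2^{-3k/10}\,2^{-2R}\,.
$$
By construction, $\eta$ and $\eta_0$ can be coupled so that coordinates differ by $O(2^{-k})$.
The first integral in~\eqref{eq:variance} is therefore $O(\sigma^{2\delta-1}+2^{-3k/10})$, and the claim is proven.

\paragraph{Conclusion.}
For $m=(g,h)$ in the support of $\nu\otimes\eta$, put
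$$
p_m(u):=\frac{\nu(g)\,\eta(h)\,\varphi(u)\,\psi(m\cdot u)}{\max(1,\Phi(u))\,\max(1,\Psi(m\cdot u))}\,.
$$
Properties~$(i)$ to~$(iv)$ are immediate.
Moreover,
$$
\int\sum_mp_m\ge\int\varphi\,\Phi-\int\varphi\cdot(\Phi-1)_+-\int\psi\cdot(\Psi-1)_+\,,
$$
so~$(v)$ follows from~\eqref{eq:variance} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Transport of rational points}

\begin{crllr} \label{cor:count}
In the setting of Proposition~\ref{prop:transport}, there exist $c,\kappa_1>0$ with the following property.
Let $D$ be large and put $k:=\lfloor c\log D\rfloor$.
Let $E\subseteq U$ be a set of matrices $u$ such that $Du$ is an integer matrix.
For any of the transports, the set
$$
\{m\cdot u : u\in E,\ p_m(u)>0\}
$$
has at least $|E|-O(D^{2-\kappa_1})$ elements.
\end{crllr}

\begin{proof}
Put $\ell:=1-\sum_mp_m$.
By~$(iv)$, the set has at least $|E|-\sum_{u\in E}\ell(u)$ elements.
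Cover $U$ with balls of radius $D^{-\kappa_0}$ and bounded overlap.
Theorem~\ref{th:hecke}, with~$(iii)$ and~$(v)$, gives
$$
\sum_{u\in E}\ell(u)\ll D^2\left(2^{-\kappa k}+2^{Ck}D^{-\kappa_0}\right).
$$
Take $c:=\kappa_0/(2C)$.
\end{proof}

\section{Density of the reachable states} \label{sec:density}

\subsection{Standard transports and denominators}

A transport is \emph{standard of type $i$}, where $i\in\{1,2,3\}$, if $U=V=U_0$, $\theta_0=i$, $y_0=1$, and $\varepsilon=1/20$.
We fix one value of $\Lambda$ that suits all three types, and we discard the moves for which $p_m$ vanishes identically.
Each remaining move satisfies $h=u^{-1}gv$ for some $u,v\in U_0$.
Hence, for large $k$, we have $|\theta(h)-i|\le1/5$, and both rows of $h$ have slopes in $[1/2,2]$.

Let $\calr_0$ be the set of all $g^{-1}h$, with $g\in AM$ and $h\in BM$, such that $h$ is positive and both rows of $h$ have slopes in $[1/2,2]$.
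The moves of a standard transport map $\calr$ into $\calr_0$.

Put
$$
\calo_D:=\{u\in\Gamma : Du\text{ is an integer matrix and }Du_{22}\text{ is prime to }b\}\,.
$$
Every element of $\calo_D$ has denominator $D$.
The set $\calo_D$ is stable under multiplication, on either side, by matrices congruent to the identity modulo $b$.
For $q:=b^k$ and each integer $\xi$ with $0\le\xi<q^2$, put
$$
x_\xi:=\twotwo{q}{\xi/q}{0}{1/q}\,.
$$
The $q^2$ sets $x_\xi\calo_D$ are contained in $\calo_{Dq}$.
They are pairwise disjoint, because the second column of $Dq\,x_\xi u$ has slope $\xi$ modulo $q^2$ for every $u\in\calo_D$.
Finally,
\begin{equation} \label{eq:push}
\text{the moves of a transport in the classes }(x_\xi^{-1},1)\text{ map }\calo_D\text{ into }x_\xi\calo_D\,.
\end{equation}

Thus we can multiply the denominator by $q$ and the number of states by $q^2$, provided that the states avoid the small set where the transport loses mass.
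Proposition~\ref{prop:approx} guarantees this for the first few steps.
The next lemma shows that the good distribution lasts much longer.

\subsection{An entropy inequality}

Let $\calp_j$ be the partition of $U_0$ into dyadic cubes of side $2^{-j}$ in the entries $(u_{11},u_{12},u_{21})$.
For a probability measure $\mu$ on $U_0$, put
$$
\Delta(\mu,j):=3j-H(\mu,\calp_j)\,.
$$
This quantity is at least $-O(1)$, is non-decreasing in $j$, and grows by at most $3$ when $j$ grows by $1$.
If a set is a union of $O(2^{3j-s})$ cells of $\calp_j$, then its $\mu$-measure is at most
\begin{equation} \label{eq:small}
(\Delta(\mu,j)+O(1))/s\,.
\end{equation}

Let $(p_m)$ be an average of standard transports with the same $k$, in which each type has total weight $1/3$.
Put $j_1:=C'k$, where $C'\ge2\Lambda$ is a large integer.
For $u\in U_0$, let $\bar p_m(u)$ be the infimum of $p_m$ over the $2^{-j_1/2}$-neighborhood of the $\calp_{j_1}$-cell of $u$.
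The functions $\bar p_m$ are constant on these cells.
By Proposition~\ref{prop:transport}.$(iii)$, we can fix $C'$ so that
\begin{equation} \label{eq:leak}
\int_{U_0}\Big(1-\sum_m\bar p_m\Big)\ll2^{-\kappa k}\,.
\end{equation}

Given $\mu$, put $\pi:=\int(1-\sum_m\bar p_m)\,d\mu$.
Let the pair $(u,m)$ have law $\mu(du)\,\bar p_m(u)/(1-\pi)$, and let $\mu'$ be the law of $m\cdot u$.

\begin{lmm} \label{lem:entropy}
If $\pi\le1/2$ then, for every $j\ge j_1+R$,
$$
(1-\pi)\,\Delta(\mu',j)\le\frac{\Delta(\mu,j-R)+\Delta(\mu,j)+\Delta(\mu,j+R)}{3}+O(1)\,.
$$
\end{lmm}

\begin{proof}
Let $Q$ be the cell of $u$ in $\calp_{j-R}$, and let $Q'$ be the cell of $m\cdot u$ in $\calp_j$.
Given $(Q,m)$, the law of $u$ is the normalized restriction $\mu_Q$ of $\mu$ to $Q$.
We have
$$
H(Q')=H(Q,m)+H(Q'\mid Q,m)-H(m\mid Q')-H(Q\mid m,Q')\,.
$$
The first term is $\E[-\log\mu(Q)-\log\bar p_m(Q)]+O(1)$.
The last term is $O(1)$, since the Lipschitz constant of $m^{-1}$ is $O(2^R)$.
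For the same reason, $\bar p_m(Q)\le p_m(m^{-1}\cdot v)$, where $v$ is a point of $Q'$ chosen once and for all.
The latter numbers add up to at most $1$ as $m$ varies, so Gibbs' inequality gives $H(m\mid Q')\le\E[-\log\bar p_m(Q)]$.
Hence
\begin{equation} \label{eq:chain}
H(Q')\ge\E[-\log\mu(Q)]+H(Q'\mid Q,m)-O(1)\,.
\end{equation}

Let us estimate the conditional entropy.
Fix $Q$ and a point $u_Q\in Q$, and write
$$
u=u_Q\exp X,\qquad X=\twotwo{\alpha}{\beta}{\gamma}{-\alpha}=O(2^{R-j})\,.
$$
Identify $X$ with the polynomial $F(z):=\beta+2\alpha z-\gamma z^2$.
We have $m\cdot u=(m\cdot u_Q)\exp(h^{-1}Xh)$.
With $\theta:=\theta(h)$ and $d:=h_{22}$, Equation~\eqref{eq:gauss} gives
$$
h^{-1}Xh=B_{y(h)}^{-1}\twotwo{F'(\theta)/2}{d^2F(\theta)}{d^{-2}\gamma}{-F'(\theta)/2}B_{y(h)}\,.
$$
Write $[\,\cdot\,]_j$ for rounding to precision $2^{-j}$.
Since $d^2\asymp2^R$, the entropy of $Q'$ given this cell $Q$ and this move $m$ equals, up to $O(1)$,
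$$
\mathcal H_Q(\theta):=H\big([F(\theta)]_{j+R},\,[F'(\theta)]_j\big)\le3R+O(1)\,,
$$
where $F$ is distributed according to $\mu_Q$.

Let $\theta_i\in[i-1/5,i+1/5]$ for $i=1,2,3$.
By the chain rule,
$$
\mathcal H_Q(\theta_i)\ge H\big([F(\theta_i)]_j,[F'(\theta_i)]_j\big)+H\big([F(\theta_i)]_{j+R}\bigm|[F]_j\big)-O(1)\,.
$$
The three values $F(\theta_i)$ are coordinates for $F$.
So the second terms add up to at least $H([F]_{j+R})-H([F]_j)-O(1)$.
The three polynomials $(z-\theta_i)^2$ form a basis, and $(F(\theta_i),F'(\theta_i))$ determines the two coefficients of $F$ in that basis other than the $i$th.
By Shearer's inequality, the first terms add up to at least $2H([F]_j)-O(1)$.
All changes of coordinates have bounded distortion, and so
\begin{equation} \label{eq:shearer}
\sum_{i=1}^3\mathcal H_Q(\theta_i)\ge H(\mu_Q,\calp_j)+H(\mu_Q,\calp_{j+R})-O(1)\,.
\end{equation}

Inequality~\eqref{eq:chain} now reads
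$$
\Delta(\mu',j)\le\E\big[3(j-R)+\log\mu(Q)\big]+\E\big[3R-\mathcal H_Q(\theta(h))\big]+O(1)\,.
$$
The negative part of the first bracket has bounded $\mu$-expectation, and the second bracket is at least $-O(1)$.
After multiplying by $1-\pi$, we may therefore raise the total weight of each type, on each cell $Q$, to $\mu(Q)/3$ at a cost $O(1)$.
By~\eqref{eq:shearer}, we obtain
$$
(1-\pi)\Delta(\mu',j)\le\Delta(\mu,j-R)+3R-\frac13\sum_Q\mu(Q)\big(H(\mu_Q,\calp_j)+H(\mu_Q,\calp_{j+R})\big)+O(1)\,.
$$
The sum over $Q$ equals $9R+2\Delta(\mu,j-R)-\Delta(\mu,j)-\Delta(\mu,j+R)$.
\end{proof}

The symmetry of the lemma is what matters.
Precision spreads across the scales like a random walk, so $N$ steps use up about $R\sqrt N$ digits instead of $RN$.

\subsection{Full exponent}

Put $E_D:=\calr_0\cap U_0\cap\calo_D$.

\begin{prpstn} \label{prop:exponent}
For every $\epsilon>0$, there are arbitrarily large $D$ such that $|E_D|\ge D^{2-\epsilon}$.
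\end{prpstn}

\begin{proof}
Let $L$ be a large integer, and let $k$ tend to infinity; this is the limit to which $o(1)$ refers.
Put $q:=b^k$, $j_2:=j_1+R$, and $j_0:=j_2+LR$.

By Proposition~\ref{prop:approx}, we can pick one reachable state with denominator $2^{O(j_0)}$ in each of $\gg2^{3j_0}$ cells of $\calp_{j_0}$.
Each such state $u$ satisfies $k_1uk_2\in\calo_{\den(u)}$ for some $k_1,k_2\in\SL{\Z}$, which matter only modulo $b$.
A proportion $j_0^{-O(1)}$ of the states share the same $k_1$ and $k_2$ and the same denominator $D_0$.
Let $\mu_0$ be the uniform probability on those states.
Then
$$
\Delta(\mu_0,j)\le3(j-j_0)_++O(\log j_0)
\qquad\text{and}\qquad
D_0\le q^{C_0L},
$$
where $C_0$ does not depend on $L$ or $k$.
Fix an integer $C_2\ge\max(1,2C_0/\epsilon)$ and put $N:=C_2L$.

For $0\le n<N$, define $\pi_n$ and $\mu_{n+1}$ from $\mu_n$ as in Lemma~\ref{lem:entropy}.
We use the uniform average, over the three types and over all $\xi$, of standard transports in the classes $(x_\xi^{-1},1)$.
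For $n=0$, the classes are $(k_1^{-1}x_\xi^{-1},k_2)$ instead.

We claim that $\pi_n\le1/(2N)$ for every $n<N$, if $L$ is large and $k$ is large in terms of $L$.
Assume this for the indices below $n$, so that $\prod_{l<n}(1-\pi_l)\ge1/2$.
For $i\in\N$, put $d_l(i):=\Delta(\mu_l,j_2+iR)/R$, and put $d_l(-1):=d_l(0)$.
Lemma~\ref{lem:entropy} and the monotonicity of $\Delta$ give
$$
(1-\pi_l)\,d_{l+1}(i)\le\frac{d_l(i-1)+d_l(i)+d_l(i+1)}3+o(1)\,,
$$
uniformly in $i$.
With $\gamma:=1/(2C_2)$, we have
$$
d_0(i)\le3(i-L)_++o(1)\le\frac6\gamma\,e^{-\gamma L}\cosh(\gamma i)+o(1)\,.
$$
Averaging over three consecutive points multiplies $\cosh(\gamma i)$ by $(1+2\cosh\gamma)/3\le e^{\gamma^2}$.
Therefore
$$
d_n(0)\le\frac{12}\gamma\,e^{\gamma^2N-\gamma L}+o(1)=\frac{12}\gamma\,e^{-\gamma L/2}+o(1)\,.
$$
By~\eqref{eq:leak}, the function $1-\sum_m\bar p_m$ exceeds $2^{-\kappa k/2}$ on only $O(2^{3j_1-\kappa k/2})$ cells of $\calp_{j_1}$.
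By~\eqref{eq:small},
$$
\pi_n\le\frac{2\Lambda}{\kappa}\,d_n(0)+o(1)\le\frac{24\Lambda}{\kappa\gamma}\,e^{-\gamma L/2}+o(1)\,.
$$
This is less than $1/(2C_2L)$ for large $L$, which proves the claim.

By~\eqref{eq:push}, the measure $\mu_n$ is supported on $E_{D_0q^n}$ for $n\ge1$, and each point of its support determines the value of $\xi$ used in the last step.
Proposition~\ref{prop:transport}.$(iv)$ then gives
$$
\max_v\mu_{n+1}(v)\le\frac{q^{-2}}{1-\pi_n}\max_u\mu_n(u)\,.
$$
With $D:=D_0q^N$, we conclude that $|E_D|\ge q^{2N}/2=D^2/(2D_0^2)\ge D^{2-\epsilon}/2$.
Since $\epsilon$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Positive density}

\begin{thrm} \label{th:density}
There exists $c_0>0$ such that $|E_D|\ge c_0D^2$ for infinitely many $D$.
\end{thrm}

\begin{proof}
Let $c$ and $\kappa_1$ be given by Corollary~\ref{cor:count} for standard transports of type $1$.
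For large $D$, put $q:=b^{\lfloor c\log D\rfloor}$.
Apply the corollary to $E_D$ in each of the classes $(x_\xi^{-1},1)$.
By~\eqref{eq:push}, the $q^2$ images are disjoint subsets of $E_{Dq}$, so
$$
\frac{|E_{Dq}|}{(Dq)^2}\ge\frac{|E_D|}{D^2}-O(D^{-\kappa_1})\,.
$$
Iterate, starting from a large $D$ given by Proposition~\ref{prop:exponent} with $\epsilon:=\kappa_1/2$.
The errors add up to $O(D^{-\kappa_1})$, which is less than half of the initial density.
\end{proof}

\section{Existence of a relation} \label{sec:final}

\subsection{Undoing a move}

The set $\calr$ is stable under moves.
We now show that it is almost stable under their inverses.

\begin{lmm} \label{lem:undo}
Let $m_0$ be a move and let $w_0\in G$.
Assume that $yw_0$ is positive for some positive row $y$, and that $(m_0\cdot w_0)^{-1}x$ is positive for some positive column $x$.
There exist a neighborhood $W$ of $w_0$ and $\kappa_2>0$ such that, for every $D$,
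$$
\left|\left\{w\in W\cap\Gamma : \den(w)=D,\ w\notin\calr,\ m_0\cdot w\in\calr\right\}\right|\ll D^{2-\kappa_2}\,.
$$
\end{lmm}

\begin{proof}
Write $m_0=(g_0,h_0)$.
If $W$ is a small closed neighborhood of $w_0$ with smooth boundary, then Proposition~\ref{prop:transport} applies to $U:=m_0\cdot W$ and $V:=W$.
Among the elements of $W\cap\Gamma$ with denominator $D$, let $X$ be the set of those $w$ with $m_0\cdot w\in\calr$, and let $Y$ be the set of those in $\calr$.
Then $Y\subseteq X$.

Apply Corollary~\ref{cor:count} to $m_0\cdot X$, with $D\den(g_0)\den(h_0)$ in place of $D$, in the classes $(g_0^{-1},h_0^{-1})$.
For each move $m=(g,h)$ of the transport, $g_0g$ and $h_0h$ belong to $\SL{\Z}$.
So, for $w\in X$, the state $m\cdot(m_0\cdot w)$ is reachable and has denominator $D$.
The image of $m_0\cdot X$ is thus contained in $Y$, and $|Y|\ge|X|-O(D^{2-\kappa_1})$.
\end{proof}

\subsection{Proof of the main result}

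\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{lem:mirror}, it suffices to find an element of $\calr\cap S\calr S$.
Let $D$ run over the integers given by Theorem~\ref{th:density}, and put $E'_D:=SE_DS\subseteq U_0$.

Let $\mathbb P_D$ be the set of lattices $u\Z^2$, where $u\in\Gamma$ has denominator $D$.
Scaling by $D$ identifies $\mathbb P_D$ with the projective line over $\Z/D^2\Z$, so $|\mathbb P_D|\asymp D^2$.
By the choice of $U_0$, the map $u\mapsto u\Z^2$ is injective on $U_0\cap\Gamma$.
Hence both $E_D$ and $E_D'$ occupy a proportion of $\mathbb P_D$ that is bounded below.

The matrices $A$ and $B^b$ generate a Zariski dense subgroup of $\SL{\Z}$.
Since $a$ is prime to $b$, this subgroup maps onto $\SL{\Z/D^2\Z}$, and so it acts transitively on $\mathbb P_D$.
By Theorem~\ref{th:BV}, the average of the operators induced by $1$, $A^{-1}$, and $B^{-b}$ on the functions of mean zero on $\mathbb P_D$ has norm at most $1-c_1$, where $c_1>0$ does not depend on $D$.
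Take a fixed large power of this average.
We obtain a product $e$ of a bounded number of factors $A$, $B^b$ such that
$$
e^{-1}u\Z^2=u'\Z^2\qquad\text{for }\gg D^2\text{ pairs }(u,u')\in E_D\times E'_D\,.
$$
For each such pair, $z:=u^{-1}eu'$ is a bounded element of $\SL{\Z}$.
By the pigeonhole principle, there are a fixed $e\in M$ and a fixed $z$ such that, for infinitely many $D$,
\begin{equation} \label{eq:pairs}
u'=e^{-1}uz\qquad\text{for }\gg D^2\text{ pairs }(u,u')\in E_D\times E'_D\,.
\end{equation}

Select one such pair $(u_0,u_0')$, once and for all.
By the definition of $\calr_0$, we can write $u_0=g_1^{-1}h_1$ and $u_0'=\tilde g_2\tilde h_2^{-1}$, with $g_1,h_1,g_2,h_2\in M$, where $h_1$ and $h_2$ are positive and their rows have slopes in $[1/2,2]$.
Put $h_*:=g_1e\tilde g_2$ and $h_3:=\tilde h_2$.
Both belong to $M$, the columns of $h_3$ have slopes in $[1/2,2]$, and $z=h_1^{-1}h_*h_3^{-1}$.
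Every pair in~\eqref{eq:pairs} thus satisfies
\begin{equation} \label{eq:zigzag}
u'h_3=e^{-1}\,(uh_1^{-1})\,h_*\,.
\end{equation}

Lemma~\ref{lem:undo} applies to the move $(1,h_1)$ at every point $w_0=vh_1^{-1}$ with $v\in U_0$: take $y:=(1,1)h_1v^{-1}$ and $x:=(1,1)^\tr$.
It also applies to the move $(1,h_3)$ at every point $w_0\in U_0$: take $y:=(1,1)$ and $x:=w_0h_3(1,1)^\tr$.
By compactness, finitely many of the neighborhoods $W$ cover $U_0h_1^{-1}$ and $U_0$, respectively.
The denominator of $uh_1^{-1}$ is $D$ times one of finitely many rational numbers.
So, for all but $o(D^2)$ of the pairs in~\eqref{eq:pairs}, the following two implications hold:
$$
u\in\calr\implies uh_1^{-1}\in\calr,
\qquad\qquad
u'h_3\in\calr\implies u'\in\calr\,.
$$
For large $D$, some pair satisfies both.
Its first component $u$ is reachable, and hence so is $uh_1^{-1}$.
By~\eqref{eq:zigzag}, $u'h_3$ is reachable, and hence so is $u'$.
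Since $u'\in E'_D\subseteq S\calr S$, the proof is complete.
\end{proof}

Theorem~\ref{th:main} decides freeness for these pairs by a single comparison, and exhaustive search finds a relation whenever $t<1$.
Our proof gives no explicit bound on the duration of that search.

\begin{open}
How does the length of a shortest relation between $A_1$ and $B_{a/b}$ grow with $a$ and $b$?
\end{open}

\begin{open}
Let $g,h\in\SL{\Q}$ be positive matrices such that $g(J)$ and $h(J)$ cover some interval $J\subseteq(0,\infty)$ with an overlap.
Which growth condition on $\{g,h\}^+$ can replace the unipotence used in Lemmas~\ref{lem:words} and~\ref{lem:triangular}, and still force a relation?
\end{open}

\begin{thebibliography}{99}

\bibitem{Beardon}
A.~F. Beardon.
The exponent of convergence of Poincar\'e series.
\emph{Proc. London Math. Soc.}, 18:461--483, 1968.

\bibitem{BH}
T.~B\'enard and W.~He.
Multislicing and effective equidistribution for random walks on some homogeneous spaces.
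Preprint, 2024.

\bibitem{BV}
J.~Bourgain and P.~P. Varj\'u.
Expansion in $SL_d(\Z/q\Z)$, $q$ arbitrary.
\emph{Invent. Math.}, 188:151--173, 2012.

\bibitem{BC}
J.~L. Brenner and A.~Charnow.
Free semigroups of $2\times2$ matrices.
\emph{Pacific J. Math.}, 77:57--69, 1978.

\bibitem{BFML}
N.~Brody, D.~Fisher, M.~Mj, and W.~van Limbeek.
Greenberg--Shalom's commensurator hypothesis and applications.
arXiv:2308.07785.

\bibitem{CN}
J.~Cassaigne and F.~Nicolas.
On the decidability of semigroup freeness.
\emph{RAIRO Theor. Inform. Appl.}, 46:355--399, 2012.
arXiv:0808.3112.

\bibitem{COU}
L.~Clozel, H.~Oh, and E.~Ullmo.
Hecke operators and equidistribution of Hecke points.
\emph{Invent. Math.}, 144:327--351, 2001.

\bibitem{KK}
S.~Kim and T.~Koberda.
Non-freeness of groups generated by two parabolic elements with small rational parameters.
\emph{Michigan Math. J.}, 2022.
arXiv:1901.06375.

\bibitem{LU}
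R.~C. Lyndon and J.~L. Ullman.
Groups generated by two parabolic linear fractional transformations.
\emph{Canad. J. Math.}, 21:1388--1403, 1969.

\bibitem{Marstrand}
J.~M. Marstrand.
Some fundamental geometrical properties of plane sets of fractional dimensions.
\emph{Proc. London Math. Soc.}, 4:257--302, 1954.

\bibitem{MY}
C.~G. Moreira and J.-C. Yoccoz.
Stable intersections of regular Cantor sets with large Hausdorff dimensions.
\emph{Ann. of Math.}, 154:45--96, 2001.

\bibitem{Smilga}
I.~Smilga.
New sequences of non-free rational points.
\emph{C. R. Math. Acad. Sci. Paris}, 2021.
arXiv:2101.00872.

\end{thebibliography}

\end{document}
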